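\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathfrak H}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\sym}{\mathrm{sym}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\EE}{\mathcal E}
\newcommand{\UU}{\mathcal U}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
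\newcommand{\sa}{\mathsf a}
\newcommand{\ssb}{\mathsf b}

\begin{document}
\title[Eisenstein integrals and two-torsion]{Equivariant iterated Eisenstein integrals and the two-torsion of an elliptic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Brown \cite{B1} constructs real analytic modular forms by iterated integration of holomorphic ones. Suppose that only Eisenstein series are allowed as integrands. Then cusp forms create obstructions from length two onwards, and only special combinations of integrals can be made modular. Two questions arise.
\begin{enumerate}
\item Where do these combinations come from? Brown obtains an infinite family from the fundamental group of the punctured Tate curve, and conjectures that there are no others \cite[\S9.4]{B1}. In Hodge-theoretic form, this asks whether a Lie algebra studied by Hain and Matsumoto \cite{HM} acts faithfully on that fundamental group.
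\item How many are there? This asks for a presentation of the same Lie algebra, and for its dimension in each weight.
\end{enumerate}

We answer both questions, in Hodge-theoretic form and in all lengths, for the group $\Gamma(2)$ and an elliptic curve punctured at its four points of order dividing two. The result is a genus one counterpart of Deligne's theorem \cite{De} on $\mathbb G_m\setminus\{\pm1\}$. It also applies to $\SL_2(\Z)$: every universal mixed elliptic motive is generated, in its Hodge realisation and up to constants, by the fundamental group of $E\setminus E[2]$. We do \emph{not} prove that a single puncture suffices at level one.

\section{Eisenstein variations}

\subsection{Definitions}\label{sectdefs}
Let $\Gamma=\Gamma(2)$. Let $\mathcal Y$ be the orbifold quotient of the upper half plane $\HH$ by $\Gamma$, and let $E$ be the universal elliptic curve over $\mathcal Y$. Put $H=H_1(E;\R)$, with integral symplectic basis $\sa,\ssb$, so that $\wedge^2H=\R(1)$. The variation
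$$V_n(r)=\mathrm{Sym}^nH\otimes\R(r)$$
has weight $-n-2r$. We call $r$ its \emph{twist}. Write $\Eis_k$ and $S_k$ for the spaces of Eisenstein series and cusp forms of even weight $k$ for $\Gamma$. Their dimensions are $2$ and $0$ for $k=2$, and $3$ and $k/2-2$ for $k\geq4$.

\begin{defn}
An \emph{Eisenstein variation} is an admissible variation of real mixed Hodge structure on $\mathcal Y$ whose weight-graded pieces are direct sums of copies of the $V_n(r)$.
\end{defn}

These form a Tannakian category. As fibre functor we take the flat sections of $\gr^W$ over $\HH$. The Tannaka group is $\GL(H)\ltimes\exp\fn$, where $\fn$ is graded by negative weights. Graded Lie algebras will be written as direct sums and completed when necessary. We use two facts from \cite[\S\S8, 16]{H1}.
\begin{itemize}
\item The Zariski closure of the monodromy is a normal subgroup $\SL(H)\ltimes\exp\fu$, the \emph{Eisenstein quotient} of the relative completion of $\Gamma$. The quotient $\fn/\fu$ is the Lie algebra of the category of real mixed Hodge--Tate structures. It is free, with one generator $z_w$ of type $\R(w)$ for each $w\geq1$.
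\item The Lie algebra $\fu$ is minimally generated by
$$\EE=\bigoplus_{n\text{ even}}\EE_n,\qquad \EE_n=\Eis_{n+2}^\vee\otimes V_n(1).$$
\end{itemize}
Thus $\EE$ is the part of $\fu$ of twist $1$, and $[\fu,\fu]$ is the part of twist $\geq2$. Lift each $z_w$ to a $\GL(H)$-eigenvector in $\fn$. By considering twists, $[z_w,\fu]\subset[\fu,\fu]$. Let $\fk$ be the free Lie algebra on $z_1,z_3,z_5,\ldots$, and put
$$\fg=\fu\rtimes\fk\subset\fn .$$

For $E=\C/\Lambda$, let $\vec v=\kappa\,\Delta(\Lambda)^{-1/12}\partial/\partial z$ be a tangent vector at the origin. The constant $\kappa>0$ will be fixed in \S\ref{sectisog}. The ambiguity by a root of unity has no effect on real mixed Hodge structures. The Lie algebra of the unipotent completion of $\pi_1(E\setminus E[2],\vec v)$ is a pro-Eisenstein variation \cite{Ho}. Its image under the fibre functor is
$$\fp=\mathbb L(\sa,\ssb,t_0,t_1,t_2,t_3)\big/\big([\sa,\ssb]=t_0+t_1+t_2+t_3\big).$$
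The indices run over the group $G=E[2]=\{0,1,2,3\}$, in which $1+2=3$. The Lie algebra $\fn$ acts on $\fp$ by derivations which kill $t_0$.

\subsection{Results}

\begin{thm}\label{thmA}
The homomorphism $\fg\to\mathrm{Der}\,\fp$ is injective. Consequently every Eisenstein variation lies in the Tannakian category generated by $H$, the fundamental group of $E\setminus E[2]$, and the constant Hodge--Tate structures.
\end{thm}

This applies in particular to the pull-back to $\mathcal Y$ of the Hodge realisation of any universal mixed elliptic motive of \cite{HM}. It also identifies $\fu$ with the unipotent part of the monodromy Lie algebra of the elliptic KZB connection in level two. The next theorem describes this Lie algebra. In Poincar\'e series, $s^d$ counts weight $-2d$.

\begin{thm}\label{thmB}\
\begin{enumerate}
\item The Lie algebra $\fg$ has a minimal presentation with generators $\EE$ and $z_1,z_3,\ldots$, and two families of relations.
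\begin{enumerate}
\item[(a)] For each even $n$ and each $r\geq2$, there are $\dim S_{n+2}$ copies of $V_n(r)$ of relations among the generators $\EE$. Their quadratic terms are linearly independent.
\item[(b)] For each odd $w$ and each $e\in\EE$, there is a relation expressing $[z_w,e]$ as an element of $[\fu,\fu]$.
\end{enumerate}
\item Both $\fg$ and $\fu$ have cohomological dimension two. The relation space $H_2(\fu)$ is a free $U\fk$-module on the relations \emph{(a)}.
\item The enveloping algebra $U\fu$ has Poincar\'e series
$$\frac{(1-s)^3(1-s-s^2)}{(1+s)(1-7s+11s^2-s^3)}=1+2s+13s^2+59s^3+281s^4+1323s^5+\cdots .$$
\end{enumerate}
\end{thm}

In \S\ref{sectforms} we show that the series in (3) counts real analytic modular forms.

\subsection{Landscape}
The analogous faithfulness statements stand as follows.
\begin{center}
\begin{tabular}{|c|c|c|}\hline
&Level one&Level two\\\hline
Genus 0&Brown \cite{B3}&Deligne \cite{De}\\
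Genus 1&open \cite{HM}, \cite[\S5.2]{Do}&Theorem \ref{thmA}\\\hline
\end{tabular}
\end{center}
At level one, Pollack \cite{Po} discovered the relations attached to cusp forms. Hain and Matsumoto \cite{HM} showed that they are motivic, using period computations of Brown \cite{B5}, and predicted a presentation of the shape of Theorem \ref{thmB}(1). The corresponding modular forms are constructed in \cite{B2}. The connection in higher level is due to Calaque and Gonzalez \cite{CG}, and its Hodge theory to Hopper \cite{Ho}. At level two, Claasen et al.\ \cite{Cl} recently found Pollack relations and zeta generators in low degrees, and proposed a conjectural generating series of equivariant integrals. We know of no earlier determination of all the relations, or of the dimensions, at a fixed level.

We borrow from Deligne the strategy of grading by depth and reducing modulo $2$. In genus zero the resulting Lie algebra is free. Here it has infinitely many relations, and the main new step is a normal form for it (\S\ref{sectmod2}). The link between depth two and modular symbols follows Goncharov \cite{G1}. The computation in \S\ref{sectcusp} is a version of Beilinson's use of the Rankin--Selberg method \cite{Be}, with a double unfolding as in \cite{DO}.

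\section{The Ihara bracket}
This section is purely algebraic. We work over $\Z_{(2)}$, and extend scalars to $\R$ when indicated. The letter $i$ denotes a non-zero element of $G$.

\subsection{First definitions}
Let $Q$ be the symmetric algebra of $H$. We view it as the ring of polynomials in a vector variable $u=(x,p)$, where $x$ corresponds to $\sa$ and $p$ to $\ssb$. Let $A$ and $O$ be its parts of even and odd degree, and put $P=(A\otimes A)\oplus(O\otimes O)$.

Let $T$ be the tensor algebra on $\bigoplus_{\alpha\in G}Q\,t_\alpha$. Its elements of \emph{depth} $r$ are written
$$\sum f_{\alpha_1\ldots\alpha_r}(u_1,\ldots,u_r)\,t_{\alpha_1}\cdots t_{\alpha_r}.$$
An element $\phi\in Q$ acts on them by multiplication by $\phi(u_1+\cdots+u_r)$, so that $H$ acts by derivations. The group $G$ acts by the translations $\tau_\beta t_\alpha=t_{\alpha+\beta}$. Each $t_\alpha$ has type $\R(1)$.

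For $f\in T$, let $d_f$ be the $Q$-linear derivation of $T$ with $d_f(t_\alpha)=[t_\alpha,\tau_\alpha f]$. It commutes with translations. Put
$$f\circ g=d_fg+fg,\qquad\{f,g\}=f\circ g-g\circ f.$$
The Jacobi identity gives $[d_f,d_g]=d_{\{f,g\}}$. Hence $\{\,,\}$ is a Lie bracket and $\circ$ is an action of it on $T$.

Suppose that $f=\sum\phi_\alpha t_\alpha$ and $g=\sum\chi_\alpha t_\alpha$ have coefficients in $A$. Put $F_{\alpha\beta}(u,v)=\phi_\alpha(u)\chi_\beta(v)-\chi_\alpha(u)\phi_\beta(v)$ and $u_0=-u_1-u_2$. Expanding the definition gives
\begin{equation}\label{bracket}
\{f,g\}_{\alpha\beta}(u_1,u_2)=F_{\alpha\beta}(u_1,u_2)+F_{\alpha+\beta,\alpha}(u_2,u_0)+F_{\beta,\alpha+\beta}(u_0,u_1).
\end{equation}

\subsection{Depths one and two}
For $\psi\in P$, write $\psi^+\in A\otimes A$ and $\psi^-\in O\otimes O$ for its two components.

\begin{defn}
Let $L_1$ consist of the elements $\sum\phi_\alpha t_\alpha$ with $\phi_\alpha\in A$ such that $\phi_0(0)=0$ and $\sum_\alpha\phi_\alpha(2u)-\phi_0(u)$ is constant.

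Let $L_2$ consist of the elements $\sum\psi_{\alpha\beta}t_\alpha t_\beta$ with $\psi_{\alpha\beta}\in P$ such that
\begin{align}
\psi_{\alpha\beta}(u_1,u_2)&=-\psi_{\beta\alpha}(u_2,u_1)=\psi_{\beta,\alpha+\beta}(u_0,u_1),\label{dihedral}\\
\psi_{00}(u_1,u_2)&=\sum_{\alpha,\beta}\psi_{\alpha\beta}(2u_1,2u_2),\label{distr}\\
\psi^-_{ii}(v,w)&=\sum_\beta\psi^-_{\beta,\beta+i}(w+v,w-v)\qquad(i=1,2,3).\label{doubling}
\end{align}
\end{defn}

In degree $n>0$, the condition defining $L_1$ reads $(1-2^n)\phi_0=2^n(\phi_1+\phi_2+\phi_3)$. So $L_1\cong A^3$, and $\phi_0\equiv0\pmod2$.

\begin{lem}
We have $\{L_1,L_1\}\subset L_2$.
\end{lem}
\begin{proof}
Let $\psi$ be given by \eqref{bracket}. Then \eqref{dihedral} is clear. We have $\sum_{\alpha,\beta}F_{\alpha\beta}(2u,2v)=F_{00}(u,v)+e(u)-e(v)$ for some $e\in A$. The terms in $e$ cancel in the cyclic sum, which proves \eqref{distr}.

Next, $\sum_\beta F_{i\beta}(u,2v)-F_{i0}(u,v)$ is an even polynomial in $u$ alone. Put $y=w+v$ and $y'=w-v$. Then
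\begin{align*}
\sum_\beta\psi_{\beta,\beta+i}(y,y')&\equiv F_{i0}(y',w)-F_{i0}(y,w),\\
\psi_{ii}(v,w)&\equiv F_{i0}(y,v)-F_{i0}(y,w),
\end{align*}
modulo terms which are even in each of $y,y'$ in the first line, and in each of $v,w$ in the second. Changing the sign of $y'$ exchanges $v$ and $w$. Changing the sign of $v$ exchanges $y$ and $y'$. So both sides of \eqref{doubling} equal
$$\tfrac12\big(F_{i0}(y',w)-F_{i0}(y,w)+F_{i0}(y,v)-F_{i0}(y',v)\big).\qedhere$$
\end{proof}

\begin{lem}\label{lemL2}
The map $\psi\mapsto(\psi_{11}^+,\psi^+_{22},\psi^+_{33},\psi_{12})$ is an isomorphism $L_2\cong(\wedge^2A)^3\oplus P$. Every $\psi\in L_2$ satisfies $\psi_{00}\equiv\psi_{ii}^-\equiv0\pmod2$.
\end{lem}
\begin{proof}
A solution of \eqref{dihedral} amounts to an arbitrary $\psi_{12}$, three antisymmetric polynomials $\psi_{ii}$, and an antisymmetric, cyclically invariant $\psi_{00}$.

The right side of \eqref{distr} has the symmetries of $\psi_{00}$. It has no constant term, so it is divisible by $2$. The polynomial $\sum_\beta\psi^-_{\beta,\beta+i}$ is antisymmetric and odd in each variable, and therefore so is the right side of \eqref{doubling}. That side is also divisible by $2$, because $w+v\equiv w-v\pmod 2$ and an antisymmetric polynomial vanishes on the diagonal.

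Let $\xi=(\psi_{00},\psi^-_{ii})$, and let $\eta$ denote the remaining components. The two equations have the form $\xi=2\Theta(\xi,\eta)$ with $\Theta$ linear. In each weight these are equations in a finite free $\Z_{(2)}$-module, so they have a unique solution $\xi$ for each $\eta$.
\end{proof}

\subsection{Reduction modulo two}\label{sectmod2}
We use the name of a graded module for its Poincar\'e series. With $A$ and $O$ identified with $At_i$ and $Ot_i$, this gives
$$A=\frac{s(1+s)}{(1-s)^2},\qquad O=\frac{2s^{3/2}}{(1-s)^2}.$$

\begin{thm}\label{thmfree}
Let $\fl$ be the real Lie algebra generated by $L_1\oplus L_2$, subject only to $[f,g]=\{f,g\}$ for $f,g\in L_1$. The natural homomorphism $\fl\to(T_\R,\{\,,\})$ is injective, and $U\fl$ has Poincar\'e series
\begin{equation}\label{series}
\frac1{1-L_1-L_2+\wedge^2L_1}=\frac1{(1-A)(1-2A)-O^2}=\frac{(1-s)^4}{1-7s+11s^2-s^3}.
\end{equation}
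\end{thm}
\begin{proof}
Let $\UU$ be the associative $\Z_{(2)}$-algebra with generators $L_1\oplus L_2$ and relations $fg-gf=\{f,g\}$ for $f,g\in L_1$. Then $\UU_\R=U\fl$. It acts on $T\otimes T$, where a generator acts by $\circ$ on each factor and the Leibniz rule. We show that
\begin{equation}\label{orbit}
\UU\longrightarrow T\otimes T,\qquad h\mapsto h(1\otimes1),
\end{equation}
is injective modulo $2$. In Steps 1--3 everything is reduced modulo $2$.

\smallskip\noindent\emph{Step 1: a spanning set.}
We have $L_1=A_1\oplus A_2\oplus A_3$, where $A_i=At_i$. By Lemma \ref{lemL2} and \eqref{bracket},
$$L_2=\bigoplus_i\{A_i,A_i\}\oplus C.$$
Here $C$ consists of the elements involving only words $t_it_{i'}$ with $i,i'$ distinct and non-zero, and $\psi\mapsto\psi_{12}$ identifies $C$ with $P$. Write $C=C^+\oplus C^-$ accordingly. Formula \eqref{bracket} also gives
$$\{A_i,A_{i'}\}\subset C\quad(i\neq i'),\qquad\{A_1,A_2\}=C^+.$$

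Let $\mathcal B\subset\UU$ be the subalgebra generated by $A_1$, $A_2$ and the spaces $\ad(A_3)^mC^-$ for $m\geq0$. It contains $C$, so it is stable under $\ad(A_3)$. Since $\mathcal B$ and $A_3$ generate $\UU$, multiplication gives a surjection
\begin{equation}\label{span}
T(W)\otimes T(A_3)\longrightarrow\UU.
\end{equation}
Here $T(\cdot)$ denotes the tensor algebra, and
$$W=A_1\oplus A_2\oplus\bigoplus_{m\geq0}W_m,\qquad W_m=A^{\otimes m}\otimes O\otimes O.$$

\smallskip\noindent\emph{Step 2: two quotients of $T$.}
Let $T'$ be the quotient of $T$ by the ideal generated by $Qt_0$ and $Qt_3$. Let $T''$ be the quotient by the ideal generated by $Qt_0,Qt_1,Qt_2$. Both ideals are stable under $\circ$.

If $f\in A_1\oplus A_2\oplus C$, every word in $\tau_1f$ or $\tau_2f$ contains $t_0$ or $t_3$. So $d_f=0$ on $T'$, and $f$ acts on $T'$ by left multiplication. In the same way, $f$ acts by zero on $T''$. An element $\phi t_3\in A_3$ acts on $T''$ by left multiplication, and on $T'$ by the derivation
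$$d_\phi:\quad t_1\mapsto[t_1,\phi t_2],\qquad t_2\mapsto[t_2,\phi t_1].$$
Therefore \eqref{span}, followed by \eqref{orbit} and the projection to $T'\otimes T''$, sends $b\otimes h$ to $\iota(b)\otimes h$. Here $\iota:T(W)\to T'$ is the algebra homomorphism which is the inclusion on $A_1$ and $A_2$, and is given on $W_m$ by
$$\phi_1\otimes\cdots\otimes\phi_m\otimes\theta\otimes\theta'\ \mapsto\ d_{\phi_1}\cdots d_{\phi_m}[\theta t_1,\theta't_2].$$

\smallskip\noindent\emph{Step 3: $\iota$ is injective.}
Order the words in $t_1,t_2$ of a given length first by the number of letters $t_1$, and then lexicographically with $t_1<t_2$. This order is compatible with concatenation. The smallest word in the displayed image of $W_m$ is $t_1t_2^{m+1}$. Label its variables $v_0,\ldots,v_{m+1}$. Its coefficient is
\begin{equation}\label{lead}
\theta(v_0+\cdots+v_m)\,\phi_1(v_1)\cdots\phi_m(v_m)\,\theta'(v_{m+1}).
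\end{equation}

The algebra $T(W)$ is a direct sum of tensor products of the spaces $A_1$, $A_2$, $W_m$. Attach to each summand the corresponding concatenation of the words $t_1$, $t_2$, $t_1t_2^{m+1}$. Its image involves no smaller word. It therefore suffices to fix a word and show that the coefficient of that word is injective on the sum of the summands attached to it.

Cut the word into an initial power of $t_2$ and blocks $t_1t_2^n$. The coefficient map is a tensor product over these pieces, and it is injective on the initial piece. A block $t_1t_2^n$ comes from $A_1\otimes A_2^{\otimes n}$, or from $W_m\otimes A_2^{\otimes(n-m-1)}$ with $0\leq m<n$. In the first case the coefficient has even degree in each of $v_1,\ldots,v_n$. In the second case, by \eqref{lead}, it has odd degree in $v_{m+1}$ and even degree in every later variable. So the images are in direct sum. Each of these maps is injective, since $v_0\mapsto v_0+\cdots+v_m$ is an invertible change of variables. This proves the claim.

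\smallskip\noindent\emph{Step 4: return to characteristic zero.}
We have shown that, modulo $2$, the map \eqref{span} is bijective and \eqref{orbit} is injective. In each weight, lift a basis of $\UU/2\UU$. By Nakayama's lemma the lifts generate $\UU$, and their images in the free module $T\otimes T$ are independent. So $\UU$ is free and \eqref{orbit} is injective.

An element of $\fl$ which maps to zero in $T_\R$ acts by zero on $T_\R\otimes T_\R$. It therefore vanishes. Finally, $W=2A+O^2/(1-A)$, so \eqref{span} gives the middle term of \eqref{series}. Lemma \ref{lemL2} shows that it equals the left-hand term.
\end{proof}

\subsection{Quadratic relations}
From now on the coefficients are real. Let $K$ be the kernel of the bracket $\wedge^2L_1\to L_2$. For $n\geq0$ even and $j\geq0$, put
$$m(n,j)=\begin{cases}\dim S_{n+2}+\dim\Eis_{n+2}&j\text{ even},\\ \dim S_{n+2}&j\text{ odd}.\end{cases}$$

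\begin{prop}\label{propK}
The multiplicity of $V_n(j+2)$ in $K$ is at most $m(n,j)$. If equality holds for all $n$ and $j$, then the cokernel of the bracket is $\bigoplus_{w\geq3\text{ odd}}\R(w)$.
\end{prop}
\begin{proof}
Let $M$ be the kernel of the map $(A\otimes A)^3\to P$ which sends $(F_{12},F_{31},F_{23})$ to
$$F_{12}(u_1,u_2)+F_{31}(u_2,u_0)+F_{23}(u_0,u_1).$$
By \eqref{bracket}, there is a map $K\to M$. It is defined over $\Z_{(2)}$, and we claim that it is injective. Suppose that $F$ is an integral element of its kernel which is not divisible by $2$. Modulo $2$ we have $F_{0\alpha}=0$, so the $(i,i)$ component of \eqref{bracket} gives $F_{ii}=0$. Thus $F\equiv0$, a contradiction.

Let $\GL_2$ act by linear substitutions in the pair $(u_1,u_2)$. By Cauchy's formula, the multiplicity space of $V_n(j+2)$ in $P\,t_1t_2$ is $\mathrm{Sym}^n\otimes\det^j$. The three copies of $A\otimes A$ are the fixed spaces of three reflections. Each has dimension $n/2+1$ if $j$ is even, and $n/2$ if $j$ is odd.

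A linear form which kills all three fixed spaces is negated by each reflection. Products of two reflections generate $\Gamma(2)$ up to sign, and this group is Zariski dense in $\SL_2$. So such a form exists only when $n=0$ and $j$ is odd. Hence $M$ has multiplicity $n/2+2$ for $j$ even, and $\max(n/2-1,0)$ for $j$ odd. These are the numbers $m(n,j)$.

By Lemma \ref{lemL2}, the difference $L_2-\wedge^2L_1$ of characters equals $P-3A^2$. So if $K\cong M$, the two cokernels are isomorphic.
\end{proof}

\section{The action on the fundamental group}

\subsection{Symbols}
Let $D^1\fp$ be the ideal generated by the $t_\alpha$, and let $D^r\fp$ be its lower central series. Since $\fp$ is free, so is $D^1\fp$. Its abelianisation is $\bigoplus Qt_\alpha$. Thus
$$\gr_D\fp=H\ltimes\mathbb L\Big(\bigoplus_\alpha Qt_\alpha\Big),$$
where the second factor is the space of Lie elements in $T$. Let $D^r\fn$ consist of the elements which raise this filtration by $r$.

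Translation by $\alpha\in G$ is an automorphism of the family $E\setminus E[2]$ which moves the base point. The torsor of paths between the two base points is again a pro-Eisenstein variation. It follows that the automorphism $\tau_\alpha$ of $\fp$, which fixes $H$, commutes with $\fn$ modulo inner derivations. In particular, if $\delta\in\fn$, then $\delta(t_\alpha)=[t_\alpha,g]$ for some $g$ of weight $\leq-2$. Hence $\fn=D^1\fn$.

\begin{lem}\label{lemsym}
Let $\delta\in D^r\fn$. There is a unique Lie element $f=\sym(\delta)\in T$ of depth $r$ such that $\delta$ induces $d_f+\ad f$ on $\gr_D\fp$, where $d_f$ is extended by zero on $H$. This defines a $\GL(H)$-equivariant homomorphism $\gr_D\fn\to(T,\{\,,\})$. If $r=2$, then $f$ satisfies \eqref{dihedral}.
\end{lem}
\begin{proof}
Let $\bar\delta$ be the induced derivation. Its restriction to $H$ is a $1$-cocycle of the abelian Lie algebra $H$ with values in $\gr^r_D\fp$. This is a direct summand of a free $Q$-module, so by the Koszul complex its $H^0$ and $H^1$ vanish. Hence there is a unique $f$ such that $\delta_0=\bar\delta-\ad f$ kills $H$.

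Since $\gr_D\fp$ has trivial centre, $\ad g$ raises the filtration by $r$ only if $g\in D^r\fp$. So $\tau_\alpha\delta_0\tau_\alpha^{-1}-\delta_0$ is inner. It kills $H$, and therefore vanishes. As $\delta_0(t_0)=[t_0,f]$, we get $\delta_0=d_f$. Computing the commutator of two such derivations on $H$ gives the bracket $\{\,,\}$.

Finally, lift $f$ to $\tilde f\in\fp$, and apply $\delta-\ad\tilde f$ to the relation $[\sa,\ssb]=\sum t_\alpha$. This gives $\sum_\alpha[t_\alpha,\tau_\alpha f]\in H\cdot\gr^{r+1}_D\fp$. So this sum vanishes when its variables add up to zero. For $r=2$, the coefficient of $t_0t_\alpha t_\beta$ gives the cyclic symmetry in \eqref{dihedral}. The antisymmetry holds because $f$ is a Lie element.
\end{proof}

Symbols of depth one have twist $1$. So elements of $\fn$ of twist $\geq2$ lie in $D^2\fn$.

\subsection{Level one and isogenies}\label{sectisog}
Let $\fn'$ and $\fp'=\mathbb L(\sa,\ssb)$ be the corresponding objects for $\SL_2(\Z)$ and $E\setminus\{0\}$, and put $t=[\sa,\ssb]$. Lemma \ref{lemsym} holds for them, with $G$ trivial. We use two known facts.
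\begin{enumerate}
\item[(F1)] For each even $n\geq2$, the Lie algebra $\fn'$ has one Eisenstein generator $V_n(1)$. Its image in $\mathrm{Der}\,\fp'$ contains a derivation $\epsilon$ with $\epsilon(t)=0$ and $\epsilon(\sa)=[\ad_\sa^nt,\sa]$. See \cite[\S15]{H1} and \cite{HM}.
\item[(F2)] Identify the de Rham fibre at $\partial/\partial q$ with the completion of $\fp'_\C$. Put
$$\mathsf r=\frac{\ad_\ssb}{e^{\ad_\ssb}-1}(\sa).$$
Then $x_0\mapsto\mathsf r$, $x_1\mapsto t$ is a morphism of mixed Hodge structures from the fundamental Lie algebra of $\mathbb P^1\setminus\{0,1,\infty\}$. Consequently, for each odd $w\geq3$, the image of $\fn'_\C$ contains, besides the derivations $\epsilon$, a zeta element $\sigma$ with
$$\sigma(t)=0,\qquad\sigma(\mathsf r)=[\varphi(\mathsf r,t),\mathsf r].$$
Here $\varphi$ is a homogeneous Lie polynomial of degree $w$, equal to $\ad_{x_0}^{w-1}x_1$ plus terms of higher degree in $x_1$. See \cite[\S18]{H2}, \cite[\S3]{B4} and \cite[Part 4]{HM}.
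\end{enumerate}

Multiplying the tangent vector by a unit $\nu$ changes the action of $\delta$ by $\pm\langle\nu,\delta\rangle\,\ad\,t$. Here $\langle\nu,\cdot\rangle$ is the Kummer class of $\nu$, which is non-zero only in weight $-2$. The part of $\fn'$ of weight $-2$ is $\R z_1$. We choose $\kappa$ so that its symbol vanishes.

Let $G'\subset G$ be a subgroup and let $\pi:E\to E'=E/G'$ be the isogeny. Pulling back along the family $E'$ gives a homomorphism $\fn\to\fn'$, written $\delta\mapsto\delta'$. The isogeny induces a surjection $\fp\to\fp'$. It is $\pi_*$ on $H$, and it sends $t_\alpha$ to $t$ if $\alpha\in G'$ and to $0$ otherwise. If $\pi_*\vec v=\nu\,\vec v\,'$, then
\begin{equation}\label{isog}
\pi(\sym\,\delta)=\sym\,\delta'\pm\langle\nu,\delta\rangle\,t.
\end{equation}

\begin{prop}\label{propdepth1}
The symbol maps $\EE\oplus\R z_1$ isomorphically onto $L_1$.
\end{prop}
\begin{proof}
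Write $\sym\,\delta=\sum\phi_\alpha t_\alpha$. Let $\Lambda_i\supset\Lambda$ be the three lattices containing $\Lambda$ with index two.

First let $\delta\in\EE_n$ with $n>0$. Comparing \eqref{isog} for $G'=0$ and $G'=G$ gives $\phi_0(u)=\sum_\alpha\phi_\alpha(2u)$. So the symbol lies in $L_1$. The three maps $\EE_n\to V_n(1)$ given by $G'=\{0,i\}$ are dual to the Eisenstein series $G_k(\Lambda_i)$ of weight $k=n+2$. Their constant terms at the three cusps are proportional to the cyclic permutations of $(2^k,1,1)$, so they are independent. By (F1) and \eqref{isog}, the symbol is injective on $\EE_n$. The dimensions agree.

In weight $-2$, equation \eqref{isog} gives $\phi_0=0$ and $\phi_i=\pm\langle\nu_i,\delta\rangle$, where $\nu_i^{12}=\Delta(\Lambda_i)/\Delta(\Lambda)$. The orders of these three units at the cusps are the cyclic permutations of $(2,-1,-1)$, and their product is $-2^{12}$. So their Kummer classes are independent. The space $\EE_0\oplus\R z_1$ has dimension three, which completes the proof.
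\end{proof}

\subsection{Zeta elements}

\begin{prop}\label{propzeta}
For $w\geq3$ odd, $\sym(z_w)$ is a non-zero element of $L_2$. Its type $\R(w)$ does not occur in $\wedge^2L_1$.
\end{prop}
\begin{proof}
The $\SL(H)$-invariants in $V_m(1)\otimes V_m(1)$ have even twist $m+2$, which proves the last assertion. In particular, changing $z_w$ by a commutator of the same type does not change its symbol, at either level.

Put $j=w-2$ and $\det(u_1,u_2)=x_1p_2-x_2p_1$. By invariance, the symbol of $z_w$ is $c\det(u_1,u_2)^jt\,t$ at level one, and $\sum c_{\alpha\beta}\det(u_1,u_2)^jt_\alpha t_\beta$ at level two.

\smallskip\noindent\emph{The constant $c$ is non-zero.}
It suffices to show that $\R(w)$ occurs in the $\GL(H)$-module of depth two symbols of $\fn'_\C$. This property does not depend on the fibre functor, so we may use (F2).

Let $n=w-1$ and $f=\ad_\sa^nt$. Both $\sigma$ and $\epsilon$ have symbol $f$. So $\sigma-\epsilon$ raises depth by two; call its symbol $\psi$. Write
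$$\mathsf r=\sa+\rho,\qquad\rho=B(\ad_\ssb)\,t,\qquad B(p)=\frac1p-\frac1{e^p-1}.$$
Modulo $D^3$ we have $\varphi(\mathsf r,t)=f+\dot f+\varphi_2(\sa,t)$. Here $\varphi_2$ is the part of $\varphi$ which is quadratic in $x_1$, and
$$\dot f=\sum_{a+b=n-1}\ad_\sa^a[\rho,\ad_\sa^bt].$$
Also $\epsilon(\rho)=d_f\rho+[f,\rho]$ modulo $D^3$. Evaluating $\sigma-\epsilon$ on $\mathsf r$ therefore gives
$$[\psi,\sa]=[\dot f+\varphi_2,\sa]-d_f\rho.$$
In the variables $u_l=(x_l,p_l)$, with $u_0=-u_1-u_2$, this reads
$$\psi=\varphi_2+B(p_1)\frac{x_0^n-x_2^n}{x_1}+B(p_2)\frac{x_1^n-x_0^n}{x_2}-B(-p_0)\frac{x_2^n-x_1^n}{x_0}.$$
Every term has degree $j$ in the $x_l$, and $\varphi_2$ does not involve the $p_l$. The coefficient of $p^j$ in $B(p)$ is $-B_n/n!$, where $B_n$ is the Bernoulli number. So the part of $\psi$ of total degree $2j$ is
$$-\frac{B_n}{n!}\sum_{\text{cyclic}}p_1^j\,\frac{x_0^n-x_2^n}{x_1}.$$
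Apply $(\partial_{x_1}\partial_{p_2}-\partial_{x_2}\partial_{p_1})^j$. This operator is invariant under $\SL(H)$ and under cyclic permutations of $u_0,u_1,u_2$. Each of the three terms in the sum gives $-j!\,n!$, so the result is $3\,j!\,B_n\neq0$. Hence $\psi$ has a non-zero component along $\det^j$.

\smallskip\noindent\emph{The symbol lies in $L_2$.}
Since $j$ is odd, \eqref{dihedral} says that $c_{0i}=c_{i0}=c_{ii}$, and that $c_{ii'}$ has a common value $c''$ for distinct non-zero $i,i'$. An isogeny multiplies $\det$ by its degree. So \eqref{isog} gives
$$|G'|^j\sum_{\alpha,\beta\in G'}c_{\alpha\beta}=c\qquad\text{for every subgroup }G'.$$
The cases $G'=0$ and $G'=G$ give $c_{00}=c$ and \eqref{distr}. Putting $\mu=2^{-j}$, the equations have the solution
$$c_{ii}=\frac{\mu-1}3\,c,\qquad c''=\frac{(\mu-1)(\mu-2)}6\,c.$$
Since $\det(w+v,w-v)=2\det(v,w)$, equation \eqref{doubling} asks that $c_{ii}=2^{j+1}(c_{ii}+c'')$. These values satisfy it.
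\end{proof}

\section{Obstructions from cusp forms}\label{sectcusp}
Let $\fu^3=[\fu,[\fu,\fu]]$, and let $K_c$ be the kernel of the bracket $\wedge^2\EE\to[\fu,\fu]/\fu^3$.

\begin{prop}\label{propcusp}
For every $j\geq0$, the multiplicity of $V_n(j+2)$ in $K_c$ is at least $\dim S_{n+2}$.
\end{prop}

We work over $\C$ in this section. As in \cite[\S7]{B1}, we identify $V_n$ with the homogeneous polynomials of degree $n$ in $X,Y$. For a modular form $f$ of weight $n+2$, put $\underline f=f(\tau)(X-\tau Y)^nd\tau$. The symbol $\partial$ denotes the $(1,0)$ part of $d$.

\subsection{Single-valued periods}\label{sectJ}
Deligne's bigrading gives an isomorphism $\varsigma$ from $\gr^W$ of a variation to the variation itself. It is real analytic in $\tau$, functorial, and compatible with tensor products and with the Hodge filtration $F$. It pulls the connection back to $d+\Omega$, where $\Omega$ is a one-form with values in $\fn$.

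All types in $\fn$ have twist $\geq1$, so $F^0\fn=0$. By holomorphy of $F$ and Griffiths transversality, $\Omega$ has type $(1,0)$ and takes values in $F^{-1}\fn$. It acts by zero on constant variations, and it is holomorphic by flatness. Thus $\Omega$ is a sum of forms $\underline g$ with values in the summands of $\EE$. Each $g$ is holomorphic at the cusps, by admissibility, and represents the class of the corresponding extension. So the forms $g$ are a basis of the Eisenstein series.

The \emph{single-valued periods} of a variation are the matrix entries of $\varsigma^{-1}\bar\varsigma\in\exp\fn$. The image of this function in $\exp(\fn/\fu)$ is constant. So we may write $\varsigma^{-1}\bar\varsigma=J\,\mathsf k$, where $\mathsf k$ is a constant series in the $z_w$ and $J$ takes values in $\exp\fu$. The function $J$ is $\Gamma$-equivariant and satisfies
\begin{equation}\label{dJ}
dJ=-\Omega J+J\,\mathsf k\,\overline\Omega\,\mathsf k^{-1}.
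\end{equation}
This system is triangular, so the coefficients of $J$ have polynomial growth at the cusps. Let $J_1$ be the component of $\log J$ in $\EE$. Then
\begin{equation}\label{dlogJ}
dJ_1=\overline\Omega-\Omega,\qquad\partial\log J\equiv-\Omega-\tfrac12[\Omega,J_1]\pmod{\fu^3}.
\end{equation}

For a $\GL(H)$-equivariant map $\xi:\wedge^2\EE\to V_n(j+2)$ and $f\in S_{n+2}$, put
$$I(\xi,f)=\int_{\Gamma\backslash\HH}\big\langle\xi(\Omega,J_1)\wedge\overline{\underline f}\big\rangle,$$
where $\langle\ \rangle$ is the invariant pairing on $V_n$.

Suppose that $\xi$ vanishes on $K_c$. By \eqref{dlogJ}, $\xi(\Omega,J_1)=\partial F$ for an equivariant function $F$ of polynomial growth. Stokes' theorem then gives $I(\xi,f)=0$; this is the obstruction of \cite[\S3.4]{B1}. So Proposition \ref{propcusp} follows from the next statement.

\begin{lem}
Fix $n$ and $j$. If $I(\xi,f)=0$ for all $\xi$, then $f=0$.
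\end{lem}

We prove this in the next two subsections. We may assume that $k=n+2\geq6$.

\subsection{Unfolding}
For a non-zero $v\in(\Z/2\Z)^2$ and even $m\geq2$, put
$$G_{m+2,v}=\sum_{(c,d)\equiv v}(c\tau+d)^{-m-2}.$$
Let $\pi_{m,v}:\EE\to V_m$ be the projection which sends $\Omega$ to $\underline G_{m+2,v}$. The coefficient of $(X-\tau Y)^{m-l}(X-\bar\tau Y)^l$ in $\pi_{m,v}J_1$ is a non-zero multiple of
\begin{equation}\label{realEis}
\sum_{(c,d)\equiv v}\frac{y}{(c\tau+d)^{m-l+1}(c\bar\tau+d)^{l+1}},\qquad y=\mathrm{Im}\,\tau.
\end{equation}
Indeed, the termwise computation of \cite[\S\S4.1, 7.4]{B1} shows that these series define an equivariant function with the same $\partial$ as $\pi_{m,v}J_1$. The differential of the difference has the form $\overline{\underline g}$ and is trivial in cohomology. So $g=0$ by Eichler--Shimura, and the difference is an invariant constant, hence zero.

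Choose $0\leq\ell\leq n$ with $\ell\equiv j\pmod2$. If $j=0$, exclude $\ell=0$ and $\ell=n$. Then $m=n+j-\ell$ and $m'=j+\ell$ are even and at least $2$. Let $\delta^j:V_m\otimes V_{m'}\to V_n$ be the transvectant. For $v\neq v'$, let $\xi$ be the antisymmetrisation of $\delta^j(\pi_{m,v}\otimes\pi_{m',v'})$. Applying $\partial$ to $\delta^j(\pi_{m,v}J_1\otimes\pi_{m',v'}J_1)$ shows that the two terms of $\xi$ contribute equally to $I(\xi,f)$.

Take first $v=(1,0)$ and $v'=(0,1)$. By the formula for $\delta^j$ in \cite[\S7.3]{B1} and \eqref{realEis}, $I(\xi,f)$ is a non-zero multiple of the Petersson product with $f$ of
$$\sum_{g\equiv1\ (2)}\frac{y^{j+1}}{(a\tau+b)^{m+2}(c\tau+d)^{\ell+1}(c\bar\tau+d)^{j+1}},\qquad g=\begin{pmatrix}a&b\\c&d\end{pmatrix}.$$
The sum converges absolutely. Every determinant in it is odd, so there are no degenerate terms. Changing the sign of the first row, we may restrict to $\det g=N>0$. The summand is then
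$$N^{-j-1}(c\tau+d)^{-k}\,\Phi(g\tau),\qquad\Phi(\tau)=\tau^{-m-2}y^{j+1}.$$

Let $T_N$ be the Hecke operators of $\Gamma$, and put $\mathcal L=\sum_{N\text{ odd}}N^{-k-j}T_N$. On $S_k$ this operator is self-adjoint and commutes with $\SL_2(\Z)$. It is invertible, because its Euler product converges absolutely. Put $h=\mathcal Lf$ and $r_\ell(h)=\int_0^{i\infty}h(\tau)\tau^\ell d\tau$. Unfolding shows that $I(\xi,f)$ is a non-zero multiple of
$$\int_\HH\Phi\,\bar h\,y^n\,dx\,dy=\overline{r_\ell(h)}\int_0^\pi(\sin\theta)^{m+\ell+1}e^{i(\ell-m-1)\theta}\,d\theta.$$
The equality follows by passing to polar coordinates and rotating each ray to the imaginary axis. The last integral has absolute value $\pi\,2^{-m-\ell-1}\binom{m+\ell+1}{\ell}$, which is non-zero.

The other pairs $(v,v')$ are obtained by the action of $\SL_2(\Z)$. We conclude that $r_\ell(h|\gamma)=0$ for every $\gamma\in\SL_2(\Z)$ and every $\ell$ as above.

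\subsection{Modular symbols}
Let $\Psi\{x,x'\}=\int_x^{x'}\underline h$ be the modular symbol of $h$. Decompose it as $\Psi^++\Psi^-$ under $\mathrm{diag}(-1,1)$. This matrix is congruent to $1$ modulo $2$. So on every Farey edge $\gamma\{0,\infty\}$, the symbols $\Psi^+$ and $\Psi^-$ are given by the periods $r_\ell(h|\gamma)$ with $\ell$ even and odd respectively. If $j>0$, one of the two therefore vanishes.

If $j=0$, then on each Farey edge
$$\Psi^+\{x,x'\}=\alpha_{xx'}\lambda_x^n-\alpha_{x'x}\lambda_{x'}^n,$$
where $\lambda_x$ is the primitive integral linear form attached to the cusp $x$. The three powers $\lambda_x^n$ at the vertices of a Farey triangle are independent. The relation around each triangle therefore shows that $\alpha_{xx'}$ depends only on $x$. Hence $\Psi^+$ has trivial class in $H^1(\Gamma,V_n)$.

In either case, the Eichler--Shimura theorem gives $h=0$, and so $f=0$. This proves the lemma and Proposition \ref{propcusp}. \qed

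\section{Proofs of the theorems}
Identify $\EE\oplus\R z_1$ with $L_1$ by Proposition \ref{propdepth1}. Give these generators degree $1$, and give $z_3,z_5,\ldots$ degree $2$. Let $\fg^r$ be the span of the brackets of total degree at least $r$. Then $\fg^r\subset D^r\fn$, so the symbol defines a homomorphism $\gr\,\fg\to T$. Let $K'$ be the kernel of $\wedge^2L_1\to\gr^2\fg$. Then $K_c\subset K'\subset K$.

\begin{lem}\label{lemKK}
We have $K'=K$, and the symbol is an isomorphism $\gr^2\fg\cong L_2$. The multiplicity of $V_n(j+2)$ in $K_c$ is exactly $\dim S_{n+2}$.
\end{lem}
\begin{proof}
For $w$ odd and $e\in\EE$, let $\rho_w(e)\in\wedge^2\EE/K_c$ be the class of $[z_w,e]$ modulo $\fu^3$. If $e\in\EE_n$, it has type $V_n(j+2)$ with $j=w-1$.

For $w=1$, the elements $z_1\wedge e-\rho_1(e)$ lie in $K'/K_c$, and they visibly form a copy of $\EE(1)$.

For $w\geq3$, we have $[z_w,e]\in\fg^3$, so $\rho_w(e)\in K'/K_c$. We claim that $\rho_w$ is injective. Let $\mathfrak q$ be the Lie algebra with generators $L_1$ and quadratic relations $K$. By its definition, $\fl$ is the free product of $\mathfrak q$ with the free Lie algebra on a complement of $\{L_1,L_1\}$ in $L_2$. By Proposition \ref{propzeta}, we may choose this complement to contain $\sym(z_w)$.

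Suppose that $\rho_w(e)=0$. Then $[z_w,e]\in\fu^3$. Taking symbols of depth three, we find that $\{\sym(z_w),e\}$ lies in the subalgebra of $T$ generated by $L_1$. By Theorem \ref{thmfree}, $[\sym(z_w),e]\in\mathfrak q$ in $\fl$. In a free product this forces $e=0$, which proves the claim.

Together with Proposition \ref{propcusp}, this shows that $V_n(j+2)$ has multiplicity at least $m(n,j)$ in $K'$. By Proposition \ref{propK}, all these inequalities are equalities, and $K'=K$. The same proposition and Proposition \ref{propzeta} give
$$L_2=\{L_1,L_1\}\oplus\bigoplus_{w\geq3\text{ odd}}\R\,\sym(z_w).$$
So the symbol maps $\gr^2\fg$ isomorphically onto $L_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
By Lemma \ref{lemKK} there is a surjection $\fl\to\gr\,\fg$. Its composite with the symbol is injective by Theorem \ref{thmfree}. Hence $\gr\,\fg\cong\fl$, and the symbol is injective on $\gr\,\fg$. A non-zero element of $\fg$ has a non-zero leading term, so it acts non-trivially on $\fp$.

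An element of $\fn$ which acts trivially on the constant variations lies in $\fu$. So the Tannaka group acts faithfully on $H$, $\fp$ and the constant variations taken together. They therefore generate the category.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
The proof of Lemma \ref{lemKK} shows that the leading terms of the relations (a) and (b) form a basis of $K$. The Lie algebra which these relations define surjects onto $\fg$, and its associated graded is a quotient of $\fl\cong\gr\,\fg$. So it equals $\fg$.

Let $Z=s/(1-s^2)$ count the generators of $\fk$, and let $V$ be the space of all generators of $\fg$. By \eqref{series} and Lemma \ref{lemKK}, the Poincar\'e series of $U\fg$ is the inverse of
$$1-V+K=(1-\EE)(1-Z)+K_c.$$
Comparing dimensions in the exact sequence
$$U\fg\otimes K\longrightarrow U\fg\otimes V\longrightarrow U\fg\longrightarrow\R\longrightarrow0$$
shows that the first arrow is injective. So the presentation is minimal and $\fg$ has cohomological dimension two. This proves (1).

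The Poincar\'e series of $U\fu$ is $1-Z$ times \eqref{series}, which is (3). The subalgebra $\fu$ also has cohomological dimension at most two, so $H_2(\fu)$ has series $K_c/(1-Z)$. By the Hochschild--Serre sequence, $H_1(\fk,H_2(\fu))$ is a quotient of $H_3(\fg)=0$. Thus $H_2(\fu)$ is a free $U\fk$-module, and its space of generators has series $K_c$. Taking quadratic terms maps $H_2(\fu)$ onto $K_c$. This map kills $\fk H_2(\fu)$, since $\fk$ acts trivially on $H_1(\fu)$. So the relations (a) are free generators, which proves (2).
\end{proof}

\begin{example}
The first relations in $\fu$ occur in weight $-8$. They form a copy of $V_4(2)$, attached to the cusp form $\eta^{12}$ of weight $6$. In weight $-10$, the space $H_2(\fu)$ has dimension $24$. The relations (a) account for $19$ dimensions. The other $5$ have no quadratic term, and are obtained by applying $z_1$ to the relations of weight $-8$. So the relations of Pollack type do not by themselves present $\fu$.
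\end{example}

\section{Real analytic modular forms}\label{sectforms}
Let $\lambda:U\fu\to V_n(r)$ be a $\GL(H)$-equivariant linear map. The function $\lambda(J)$ is $\Gamma$-equivariant. By \cite[\S7.2]{B1}, its coefficients in the basis $(X-\tau Y)^p(X-\bar\tau Y)^q$ are real analytic modular forms of weights $(p,q)$. By \eqref{dJ}, they are iterated primitives of Eisenstein series and their complex conjugates. The half-weight $d=n/2+r$ is the \emph{degree}.

\begin{cor}
The single-valued periods of all Eisenstein variations span a complex algebra isomorphic to the ring of functions on $\exp\fu$. This algebra is generated by the single-valued periods of the fundamental group of $E\setminus E[2]$. Its dimension in degree $d$ is the coefficient of $s^d$ in Theorem \ref{thmB}(3).
\end{cor}
\begin{proof}
The periods span the space of functions $\lambda(J)$, where $\lambda$ now runs over the regular functions on $\exp\fu$. We show that $\lambda(J)=0$ implies $\lambda=0$.

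Let $\mathcal I$ be a holomorphic solution of $d\mathcal I=-\Omega\mathcal I$ with values in $\exp\fu$. Then $\mathcal I^{-1}J$ is antiholomorphic. Treating $\tau$ and $\bar\tau$ as independent variables, we get $\lambda(\mathcal I(\tau)c)=0$ for all $\tau$ and some fixed $c\in\exp\fu$. The values of $\mathcal I$ along a $\Gamma$-orbit form an orbit of the monodromy group on the homogeneous space $\SL(H)\backslash(\SL(H)\ltimes\exp\fu)$. That group is Zariski dense, so $\lambda=0$.

The matrix entries of a faithful representation of a unipotent group generate its ring of functions. So the second assertion follows from Theorem \ref{thmA}, and the third from Theorem \ref{thmB}.
\end{proof}

The algebra in the corollary contains the single-valued periods of all universal mixed elliptic motives of level one.

\begin{rem}
The proof uses the congruence $\phi_0\equiv0\pmod2$ in an essential way: it makes the Ihara action triangular on the quotients $T'$ and $T''$. At level one, $\phi_0$ is the only component. The argument therefore does not show that $E\setminus E[2]$ can be replaced by $E\setminus\{0\}$ for $\SL_2(\Z)$, and that conjecture remains open.
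\end{rem}

\end{document}
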